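\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\def\dbar{\bar\partial}
\def\ddbar{\partial\dbar}
\def\C{{\mathbb C}}
\def\Po{{\mathbb P}}
\def\F{{\mathcal F}}
\def\X{{\mathcal X}}
\def\V{{\mathcal V}}
\def\I{{\mathcal I}}
\def\A{{\mathcal A}}
\def\K{{\mathcal K}}
\def\T{{\mathcal T}}
\def\E{{\mathcal E}}
\def\Re{{\rm Re\,}}
\def\Im{{\rm Im\,}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Equality in the complex Brunn-Minkowski inequality]
{Equality and stability in the complex Brunn-Minkowski inequality for K\"ahler families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If $\phi$ is a positively curved metric on the relative anticanonical bundle of a proper K\"ahler family, then
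$$
-\log\int_{X_t}e^{-\phi_t}
$$
is plurisubharmonic in $t$. We prove that it is pluriharmonic only when the family, together with its curvature current, is locally a product. The total space can be any normal space, the fibres are allowed to degenerate, and no regularity or symmetry is required of $\phi$. This follows from a description of the flat sections of the direct image of an arbitrary pseudoeffective adjoint bundle. We also obtain a Bando-Mabuchi theorem for big classes on singular spaces, and a quantitative form of Berndtsson's equality theorem with the optimal exponent.
\end{abstract}

\maketitle

\section{Introduction}

Let $p:\X\to B$ be a proper surjective holomorphic map with connected fibres $X_t$, from a connected normal complex space of dimension $N$ to a complex manifold of dimension $m\geq 1$. Our standing assumption is

\medskip
(K) {\it every point of $B$ has a neighbourhood $\Omega$ such that $p^{-1}(\Omega)$ has a proper modification which is a K\"ahler manifold.}
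\medskip

\noindent It holds if $\X$ is a K\"ahler space, or if $\X=X\times B$ with $X$ in Fujiki's class. Let $\phi$ be a possibly singular metric on $-K_{\X/B}$ over the regular part $\X_{reg}$, and assume that it is plurisubharmonic, i.e. that its local weights are. For almost every $t$ it defines a volume form $e^{-\phi_t}$ on $X_t\cap\X_{reg}$, and we put
$$
\F(t)=-\log\int_{X_t}e^{-\phi_t}.
$$
Pairs $(\X,\Delta)$ with $\Delta\geq0$ are included, since $\log|s_\Delta|^2$ can be made a part of $\phi$. The following theorem is a consequence of the positivity of direct images, \cite{B09}, \cite{BP}, in the K\"ahler form of \cite{Cao}, \cite{Wang}; see section 5.1.

\begin{thm}
If $\F>-\infty$ on a set of positive measure, then $\F$ agrees almost everywhere with a plurisubharmonic function on $B$.
\end{thm}

This is a complex counterpart of the theorems of Brunn-Minkowski and Pr\'ekopa, in which equality occurs only for translations. The complex equality problem was studied by Berndtsson in \cite{B15}, for $\X=X\times\Omega$ with $\Omega$ a strip. He assumed that $X$ is a projective manifold with $-K_X$ semipositive and $H^{0,1}(X)=0$, and that $\phi_t$ is bounded and independent of $\Im t$. His main theorem says that $\F$ is then affine only if $i\ddbar\phi_t$ moves by the flow of a holomorphic vector field. He asked whether the vanishing of $H^{0,1}$ and the boundedness are needed. He also expected a version for harmonic $F$ without the invariance in $\Im t$, but noted that his proof would then seem to need more regularity.

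Log Fano varieties were treated in \cite{BBEGZ}. The strongest result known to us is the recent theorem of Li, Sun, Wang and Zhou, \cite{LSWZ}, in which $X$ is any compact K\"ahler manifold and $e^{-\phi_t}$ is only integrable. It still concerns a fixed smooth manifold and curves that are independent of $\Im t$. The invariance is used there to show that $\partial\phi/\partial t$ lies in $L^2(e^{-\phi})$, which fails in general, already for a moving cone point $a\log|z-t|^2$. Our main result needs none of these restrictions.

\begin{thm}
Assume (K). Then $\F$ agrees almost everywhere with a pluriharmonic function if and only if every point $b$ of $B$ has a neighbourhood $\Omega$ with a biholomorphic map
$$
F:X_b\times\Omega\to p^{-1}(\Omega),\qquad F_t:=F(\cdot,t):X_b\to X_t,
$$
such that
\be
F_t^*(e^{-\phi_t})=e^{-h(t)}\nu
\ee
for a pluriharmonic function $h$ and a finite measure $\nu$. In that case all fibres are reduced and normal, and $F^*(\ddbar\phi)$ is the pullback of $\ddbar\phi_b$. Moreover:

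(i) If $\X$ is a K\"ahler space, the maps $F$ can be chosen with locally constant transition functions.

(ii) If $\X=X\times\Omega$, where $\Omega$ is a vertical strip containing $0$, and $\phi_t$ is independent of $\Im t$, then $F_t$ can be chosen as the flow of one holomorphic vector field on $X$.
\end{thm}

The assumption (K) cannot be omitted, even for a product family with a smooth metric, and it is not enough that each fibre be K\"ahler (section 8). For smooth $X$, part (ii) is the theorem of \cite{LSWZ}. For nontrivial families, results of this type were known for smooth, relatively positive metrics, \cite{B11}, and for klt Calabi-Yau pairs, \cite{CGP1}. If $B$ is compact, $\F$ is constant by Theorem 1.1. So a fibration of a compact normal K\"ahler space is locally constant as soon as $-K_{\X/B}$ has a plurisubharmonic metric that is integrable on the general fibre. This should be compared with the structure theorems for nef anticanonical bundles in \cite{CH}, \cite{MWWZ}.

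Theorem 1.2 comes from a statement about general line bundles. Let now $\X$ be a connected K\"ahler manifold, $B$ an open set in $\C^m$, and $p:\X\to B$ proper and surjective. Let $\phi$ be a plurisubharmonic metric on a line bundle $L$, with multiplier ideal $\I$, and put $E=p_*((K_\X+L)\otimes\I)$. The $L^2$ product $(U',U)_t$ of two local sections of $E$ is the density of the measure $p_*(U'\bar Ue^{-\phi})$. We call $U$ {\it flat} if $(U',U)_t$ agrees almost everywhere with a holomorphic function for every local section $U'$. For a smooth hermitian bundle this means that $U$ is parallel.

\begin{thm}
A section $U$ of $E$ over $B$ is flat if and only if over every polydisk $D\Subset B$ there are holomorphic $L$-valued $(N-1,0)$-forms $\hat u_1,\dots,\hat u_m$, with coefficients in $\I$, such that
\be
dt_k\wedge\hat u_j=\delta_{jk}U,\qquad \partial^\phi\hat u_j=0.
\ee
For $U\neq 0$ these forms satisfy $\ddbar\phi\wedge\hat u_j=0$.
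\end{thm}

The operator $\partial^\phi=e^\phi\partial e^{-\phi}$ is taken in the weak sense of section 2.1. Cao, Guenancia and P\u aun, \cite[Theorem A]{CGP2}, proved a theorem of this kind for a submersion over a disk and a metric with analytic singularities. Their form is continuous, and is defined outside the poles of $\phi$ and a discrete set of fibres. In Theorem 1.3 the metric and the fibres are arbitrary, and the forms are holomorphic everywhere.

The proof also tells us what happens when $\F$ is only close to being affine. As far as we know this is new even for smooth curves on a Fano manifold.

\begin{thm}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$, and let $c>0$. There is a constant $C$ with the following property. Let $\phi$ be a plurisubharmonic metric on $-K_X$ over $X\times\{|\Re t|<2\}$, independent of $\Im t$, with
$$
e^{-\phi_t}\geq c\,\omega^n,\qquad |\F|\leq\varepsilon,
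$$
where $0<\varepsilon\leq1$. Then there is a holomorphic vector field $V$, with $\sup|V|\leq C$, whose flow satisfies
$$
\Big|\int_X g\,F_t^*(e^{-\phi_t})-\int_X g\,e^{-\phi_0}\Big|\leq C\sqrt\varepsilon\,\|g\|_{C^1}
$$
for all smooth functions $g$ and $-1/2\leq t\leq 1/2$.
\end{thm}

If $\F$ is close to some other affine function, one first subtracts that function from $\phi$. The exponent $1/2$ is optimal (section 8). We do not know if the same rate holds in total variation.

The arguments in \cite{B15}, \cite{LSWZ} and \cite{CGP2} solve an equation on each fibre, and \cite{B15} and \cite{LSWZ} then prove that the solution is holomorphic in $t$. We work on the total space instead and never differentiate $\phi$. We add to $\phi$ a weight from the base for which H\"ormander's estimate on the base is an equality. Flatness makes it an equality on $\X$ too, and the forms $\hat u_j$ are the extremals.

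Several ingredients have earlier sources. That equality in H\"ormander's estimate produces a holomorphic form was observed for smooth metrics on compact manifolds in \cite{B09b}. Weights from the base are used to test positivity of direct images in \cite{DNWZ}. Our limit procedure follows the hard Lefschetz theorem of \cite{DPS} and its variants in \cite{Mat}, \cite{Wu}. The use of $\dbar$-exact forms in place of the vanishing of $H^{0,1}$ appears in \cite{LSWZ}.

Section 3 contains the basic estimate, and sections 4 and 5 the proofs of Theorems 1.3 and 1.2. In section 6 we apply Theorem 1.2 to K\"ahler-Einstein currents. Theorem 1.4 is proved in section 7, and section 8 gives examples.

\section{Preliminaries}

\subsection{Notation}
Let $M$ be a manifold with a K\"ahler form $\omega=ig_{a\bar b}dz^a\wedge d\bar z^b$, let $\varphi$ be a metric on $L$, and put $G=K_M+L$. For sections $w,w'$ of $G$, the expression $w\bar w'e^{-\varphi}$ is a measure that does not involve $\omega$. Together with $\omega$ this defines $L^2$-norms of all $G$-valued tensors. By contraction we identify $L$-valued $(N-1,0)$-forms $\hat u$ with $G$-valued vector fields $\gamma=\gamma^a\partial/\partial z^a$, so that $\gamma(f)=df\wedge\hat u$ for functions $f$. Put $\gamma^\flat=g_{a\bar b}\gamma^ad\bar z^b$. If $\xi$ is a section of $G$, then
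$$
\langle\dbar\xi,\gamma^\flat\rangle_\varphi=\int\frac{\partial\xi}{\partial\bar z^b}\,\overline{\gamma^b}\,e^{-\varphi}.
$$
A {\it test section} is a compactly supported $\xi$ with $\xi$ and $\dbar\xi$ in $L^2(e^{-\varphi})$. The equation $\partial^\varphi\hat u=0$ means that the integral above vanishes for all test sections.

For $\varphi$ smooth and $\gamma$ smooth with compact support, the Bochner-Kodaira formula reads
\be
\|\dbar\gamma\|^2+\int\varphi_{a\bar b}\gamma^a\overline{\gamma^b}e^{-\varphi}=\|\dbar\gamma^\flat\|^2+\|\dbar^*\gamma^\flat\|^2 .
\ee

We will also use the extension of the tangent bundle defined by $\omega$. This is the smooth bundle $W_\omega=\C\oplus T_M$ with the charts $(f,V)\mapsto(f-V(\rho),V)$, where $\rho$ is any local potential of $\omega$. The transition maps are holomorphic, because the difference of two potentials is pluriharmonic. If $\dbar s=\gamma^\flat$, then $\dbar(s-\gamma(\rho))=-\rho_a\dbar\gamma^a$. Hence, for sections of $W_\omega\otimes G$,
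\be
|\dbar(s,\gamma)|\leq C|\dbar\gamma|\quad\text{locally, if }\dbar s=\gamma^\flat.
\ee
The section $(s,\gamma)$ is holomorphic precisely when $\dbar\gamma=0$ and $\dbar s=\gamma^\flat$.

\subsection{Approximation of metrics}
Let $\phi$ be a plurisubharmonic metric on a line bundle over a K\"ahler manifold $(M',\omega)$, and let $M\Subset M'$ be open. We need three facts.

\smallskip
(A1) On a neighbourhood of $\overline M$, $\phi$ is the decreasing limit of quasi-plurisubharmonic metrics $\phi_\nu$ that are smooth outside proper analytic sets $Z_\nu$ and satisfy $i\ddbar\phi_\nu\geq-\epsilon_\nu\omega$, with $\epsilon_\nu\to0$. This is \cite[Theorem 2.3]{DPS}; for relatively compact domains see \cite[section 2.4]{Mat}.

(A2) If $M$ has a complete K\"ahler metric, so has $M\setminus Z_\nu$, \cite[Th\'eor\`eme 1.5]{D82}.

(A3) An equation $\dbar u=f$ with $u$ and $f$ in $L^2_{loc}$ extends across proper analytic sets, \cite[Lemme 6.9]{D82}.
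\smallskip

Limits will be taken by the following remark. Suppose that pointwise hermitian norms $|\cdot|_i$, volume elements included, increase almost everywhere to $|\cdot|$, and that $|\cdot|_1$ is locally bounded from below. If $\|x_i\|_i$ is bounded, then a subsequence converges weakly in $L^2_{loc}$ to some $x$, and
\be
\|x\|\leq\liminf\|x_i\|_i,\qquad \langle\xi,x_i\rangle_i\to\langle\xi,x\rangle\quad\text{whenever }\|\xi\|<\infty.
\ee
To see this, write $|x|_i=|A_ix|$ with $0<A_i\leq1$ and $A_i\to 1$. Let $x$ be a weak limit of $A_ix_i$, and note that $A_i\xi\to\xi$ in norm.

\subsection{Almost holomorphic sections}

\begin{lma}
Let $M$ be a holomorphically convex manifold, $W$ a holomorphic vector bundle and $\phi$ a plurisubharmonic metric on $L$. Consider sections of $W\otimes G$.

(1) On any open set, holomorphic sections with coefficients in $\I$ converge locally uniformly if and only if they converge in $L^2_{loc}(e^{-\phi})$.

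(2) If $x_k\in L^2_{loc}(e^{-\phi})$ and $\dbar x_k\to0$ in $L^2_{loc}(e^{-\phi})$, there are holomorphic sections $x_k'$ on $M$ such that $x_k-x_k'\to0$ in $L^2_{loc}(e^{-\phi})$.
\end{lma}

\begin{proof}
The sheaf $\mathcal S=W\otimes G\otimes\I$ is coherent. Its sections therefore form a Fr\'echet space for both topologies, and (1) follows from the open mapping theorem.

For (2), cover $M$ by a locally finite family of small coordinate balls $B_i$. H\"ormander's theorem gives solutions of $\dbar b_{k,i}=\dbar x_k$ that tend to zero in $L^2(B_i,e^{-\phi})$. Then $(x_k-b_{k,i})_i$ is a $0$-cochain of $\mathcal S$ whose coboundary tends to zero. The cohomology of a coherent sheaf on a holomorphically convex space is Hausdorff, \cite[Lemma II.1]{Prill}. So the coboundary map has closed range and is open onto it. Hence there are cochains $(c_{k,i})_i$ with the same coboundaries that tend to zero. Put $x_k'=x_k-b_{k,i}-c_{k,i}$ and use (1).
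\end{proof}

\section{H\"ormander's estimate with a remainder}

Let $M\Subset M'$, $\omega$ and $\phi$ be as in section 2.2, and assume that $M$ admits some complete K\"ahler metric. Let $\psi$ be a smooth plurisubharmonic function on $M$. Norms in this section are taken on $M$, with respect to $\omega$ and $\varphi=\phi+\psi$. Put
$$
Q(\gamma)=\int_M\psi_{a\bar b}\gamma^a\overline{\gamma^b}e^{-\varphi}.
$$
We fix a section $w$ of $G$ such that $w$ and $\dbar w$ are in $L^2$ and
$$
\dbar w=\psi_{a\bar b}\beta^ad\bar z^b,
$$
where $\beta$ is a measurable $G$-valued vector field with $Q(\beta)<\infty$.

\begin{prop}
For each $\delta>0$ there are $s$ and $\gamma$ in $L^2$ such that, with $y=w-\delta s$,
\be
\dbar s=\gamma^\flat,\qquad\langle\dbar\xi,\gamma^\flat\rangle=\langle\xi,y\rangle\quad\text{for all test sections }\xi,
\ee
and
\be
\|\dbar\gamma\|^2+Q(\gamma-\beta)+\|y\|^2+\delta\|\gamma\|^2\leq Q(\beta).
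\ee
\end{prop}

\subsection{The smooth case}
Assume first that $\omega$ is complete and that $\phi$ is smooth. Here we only require $i\ddbar\phi\geq-\delta\omega$, and the ambient manifold plays no role. Let
$$
s=(\dbar^*\dbar+\delta)^{-1}w,\qquad\gamma^\flat=\dbar s.
$$
Then $y=\dbar^*\gamma^\flat$, which gives (3.1). By completeness, smooth compactly supported forms are dense for the graph norm of $\dbar$ and $\dbar^*$. Since $\gamma^\flat$ is closed, (2.1) implies
$$
\|\dbar\gamma\|^2+Q(\gamma)\leq\|y\|^2+\delta\|\gamma\|^2 .
$$
On the other hand
$$
Q(\beta,\gamma)=\langle\dbar w,\gamma^\flat\rangle=\langle y+\delta s,y\rangle=\|y\|^2+\delta\|\gamma\|^2 .
$$
Expanding $Q(\gamma-\beta)=Q(\gamma)-2\Re Q(\beta,\gamma)+Q(\beta)$ we get (3.2).

\subsection{The nonsmooth case}
Take $\phi_\nu$ from (A1), with $\epsilon_\nu\leq\delta$, and a complete K\"ahler form $\omega_\nu$ on $M\setminus Z_\nu$. We apply the smooth case on $M\setminus Z_\nu$, with the metric $\phi_\nu$ and the form $\omega+\eta\omega_\nu$, where $\eta>0$. This is allowed, since the norms of sections of $G$, the norms of $G$-valued $(0,1)$-forms, and $Q(\beta)$ only become smaller. For the same reason a test section for $\varphi$ lies in the domain of $\dbar$ for the new norms. We obtain (3.1) and (3.2) for the new norms, with the original $Q(\beta)$ on the right.

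Let first $\eta$ decrease to zero. The norms of $s$, $y$ and $\gamma^\flat$ are bounded by (3.2), since $\delta$ is fixed. By (2.3) we get weak limits that satisfy (3.1) on $M\setminus Z_\nu$. The K\"ahler forms converge smoothly on compact subsets of $M\setminus Z_\nu$, so the fields $\gamma$ also converge weakly there. Each term on the left of (3.2) is lower semicontinuous, and so (3.2) holds for $\omega$ and $\phi_\nu$. Since $\phi_\nu$ is locally bounded from above, (A3) shows that the formulas for $\dbar s$ and $\dbar\gamma$ are valid on all of $M$.

Then let $\nu$ tend to infinity. All the norms now increase to those defined by $\varphi$, and a second application of (2.3) and of lower semicontinuity proves the proposition. \qed

\medskip
We write $s_\delta,\gamma_\delta,y_\delta$ for these solutions and put $r_\delta=y_\delta-\gamma_\delta(\psi)$. Replacing $\xi$ by $e^\psi\xi$ in (3.1) removes the weight $\psi$:
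\be
\langle\dbar\xi,\gamma_\delta^\flat\rangle_\phi=\langle\xi,r_\delta\rangle_\phi\quad\text{for all test sections }\xi.
\ee

\begin{cor}
If $w$ is orthogonal to all holomorphic sections in $L^2$, then
$$
\limsup_{\delta\to0}\big(\|\dbar\gamma_\delta\|^2+Q(\gamma_\delta-\beta)+\|y_\delta-w\|^2\big)\leq Q(\beta)-\|w\|^2 .
$$
\end{cor}

\begin{proof}
By (3.2), $y_\delta$ is bounded and $\dbar(w-y_\delta)=\delta\gamma_\delta^\flat$ tends to zero. Any weak limit of $y_\delta$ therefore differs from $w$ by a holomorphic section. Hence $\langle y_\delta,w\rangle\to\|w\|^2$, so $\|y_\delta-w\|^2=\|y_\delta\|^2-\|w\|^2+o(1)$. Insert this in (3.2).
\end{proof}

\section{Flat sections of direct images}

In this section we prove Theorem 1.3. One direction is immediate. If (1.2) holds, take $\xi=\chi(t)U'$ with $\chi$ smooth and compactly supported. This gives $\int(\partial\chi/\partial\bar t_j)(U',U)_t=0$ for all $j$, so $U$ is flat.

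Assume conversely that $U$ is flat, and fix $j$. We may take $D$ to be the unit polydisk. Then $M=p^{-1}(D)$ is holomorphically convex and has a complete K\"ahler metric.

\subsection{Approximate solutions}
Choose
$$
\psi=-4\sum_k\log(1-|t_k|^2),\qquad w=\frac{\partial\psi}{\partial t_j}\,U=\frac{4\bar t_j}{1-|t_j|^2}\,U.
$$
Let $\beta$ be $U$ times a measurable lift of $\partial/\partial t_j$; such a lift exists almost everywhere. The assumptions of section 3 hold, since $\psi_{j\bar j}^2e^{-\psi}$ is bounded.

If $U'$ is holomorphic and in $L^2$, then $\langle U',w\rangle$ is the integral over $D$ of the holomorphic function $(U',U)_t$ against $t_j$ times a function of $|t_1|,\dots,|t_m|$. This integral is zero, so Corollary 3.2 applies. Moreover $(U,U)_t$ is real and holomorphic, hence constant. In one variable
$$
\int|\psi_t|^2e^{-\psi}=\frac{4\pi}3=\int\psi_{t\bar t}\,e^{-\psi},
$$
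and therefore $Q(\beta)=\|w\|^2$. The corollary now shows that, as $\delta$ tends to zero along a sequence,
\be
\dbar\gamma_\delta\to0,\qquad\gamma_\delta(t_k)\to\delta_{jk}U,\qquad r_\delta\to0\qquad\text{in }L^2_{loc}(e^{-\phi}).
\ee
The last statement follows from the second one and from $y_\delta\to w$.

By (2.2) we can apply Lemma 2.1 to the sections $(s_\delta,\gamma_\delta)$ of $W_\omega\otimes G$. We get holomorphic sections $(\sigma_\delta,h_\delta)$, with coefficients in $\I$, such that
\be
h_\delta-\gamma_\delta\to0\quad\text{in }L^2_{loc}(e^{-\phi}).
\ee
So far we have no bound for the components of $\gamma_\delta$ along the fibres.

\subsection{Compactness}

\begin{lma}
The fields $h_\delta$ are locally uniformly bounded on $M$.
\end{lma}

\begin{proof}
Let $\K$ be the image of $p_*(W_\omega\otimes G\otimes\I)$ in $p_*(T_M\otimes G)$. It is a coherent sheaf on $D$, and the $h_\delta$ are sections of it. Remove from $D$ the critical values of $p$, and then a further nowhere dense analytic set. By Grauert's base change theorem we can arrange that, near each remaining point $t^0$, the sheaf $\K$ has a frame $e_1,\dots,e_l$ whose restrictions to each fibre are linearly independent. By the maximum principle, a family of holomorphic functions that is locally bounded outside a nowhere dense analytic set is locally bounded everywhere. It therefore suffices to bound $h_\delta$ over a neighbourhood of such a point $t^0$.

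Near $t^0$ we have $e_i^\flat=\dbar\tau_i$, with $e_i$ and $\tau_i$ in $L^2(e^{-\phi})$. We drop the index $\delta$ and write
$$
h=\sum f_i(t)e_i,\qquad\tau=\sum f_i(t)\tau_i,
$$
with $f=(f_i)$ holomorphic. Then $\dbar\tau=h^\flat$. For a small fixed $\rho>0$ put
$$
d(t)=\max(\rho^2-|t-t^0|^2,0),\qquad\chi=d^{2m+2},\qquad A^2=\langle\chi h,h\rangle_\phi .
$$
Formula (3.3) with $\xi=\chi\tau$ gives
$$
A^2=\langle\chi h,h-\gamma\rangle_\phi+\langle\tau,\chi r-\gamma(\chi)\rangle_\phi .
$$
Since $\chi$ depends only on $t$, the term $\gamma(\chi)$ involves only the components $\gamma(t_k)$. These are bounded by (4.1), as is $r$, and $h-\gamma$ is bounded by (4.2). As $\chi$ and its gradient are $O(d^{2m+1})$, we find
$$
A^2\leq C\sup d^{2m+1}|f|
$$
with $C$ independent of $\delta$.

On the other hand $A^2\geq c\int\chi|f|^2$, because $\phi$ is locally bounded from above and the $e_i$ are independent on the fibres. The mean value inequality, on a ball around $t$ with radius a small multiple of $d(t)$, then gives
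$$
d(t)^{4m+2}|f(t)|^2\leq C\int\chi|f|^2\leq CA^2 .
$$
Thus $A^2\leq CA$. It follows that $A$ is bounded, and then so is $f$ near $t^0$.
\end{proof}

A subsequence of $h_\delta$ now converges locally uniformly to a holomorphic field $\gamma$. By Lemma 2.1 and (4.2), $\gamma_\delta\to\gamma$ in $L^2_{loc}(e^{-\phi})$. Passing to the limit in (4.1) and (3.3), we see that the form $\hat u_j$ corresponding to $\gamma$ satisfies (1.2).

It remains to prove the last claim of the theorem. Where $U\neq0$, the field $\V=\gamma/U$ is holomorphic and has no zeros. Choose coordinates with $\V=\partial/\partial z^1$ and write $U=g\,dz$. Testing with smooth $\xi$ shows that the real function $|g|^2e^{-\phi}$ does not depend on $z^1$. This means that $\partial\hat u_j=\partial\phi\wedge\hat u_j$. Both sides are locally integrable on $M$, so the equation holds on all of $M$. Applying $\dbar$ to it we get $\ddbar\phi\wedge\hat u_j=0$. \qed

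\section{The anticanonical bundle}

We return to the setting of Theorem 1.2. A choice of coordinates $t$ on $\Omega\subset B$ turns $\phi$ into a metric on $-K_\X$. This is the same as a volume form $\mu$ on the regular part of $p^{-1}(\Omega)$, and $p_*\mu$ has density $e^{-\F}$.

\subsection{Reduction to a smooth total space}
Let $\pi:\tilde\X\to p^{-1}(\Omega)$ be a K\"ahler modification, and put $q=p\circ\pi$. By normality, $\pi$ is an isomorphism outside an analytic set $Z\subset p^{-1}(\Omega)$ of codimension at least two. Let $\Gamma$ be the reduced divisorial part of $\pi^{-1}(Z)$, with defining section $s_\Gamma$. Outside $\pi^{-1}(Z)$ we write $\pi^*\mu=e^{-\tilde\phi}$.

\begin{lma}
If $\Omega$ is shrunk and $k$ is large, $\Phi=\tilde\phi+k\log|s_\Gamma|^2$ extends to a plurisubharmonic metric on $L=-K_{\tilde\X}+k\Gamma$.
\end{lma}

\begin{proof}
Near any point of $\X$ choose holomorphic functions with $\alpha=df_1\wedge\dots\wedge df_N\not\equiv0$. The function $\log(|\alpha|^2/\mu)$ is plurisubharmonic on the regular part. On a normal space such a function is locally bounded from above, also near the singular points, \cite{GR}. If $\pi^*\alpha=J\,dz$, this says that $\tilde\phi+\log|J|^2$ is locally bounded from above. After shrinking $\Omega$, finitely many forms $\alpha$ suffice, and we take $k$ larger than all the orders of vanishing of $\pi^*\alpha$ along components of $\Gamma$. Then $\Phi$ is locally bounded from above outside a set of codimension two, so it extends.
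\end{proof}

The section $U=s_\Gamma^k$ of $K_{\tilde\X}+L$ satisfies $|U|^2e^{-\Phi}=\pi^*\mu$. Any section of $K_{\tilde\X}+L$ over the preimage of an open subset of $\Omega$ equals $f(t)U$ with $f$ holomorphic, since $\X$ is normal and the fibres are connected. We have
\be
(fU,U)_t=f(t)e^{-\F(t)}.
\ee

This explains Theorem 1.1. The sheaf $E=q_*((K_{\tilde\X}+L)\otimes\I(\Phi))$ is nonzero by the extension theorem of \cite{Cao}. Its $L^2$ metric is semipositive, \cite{Wang}, which means that the logarithm of the norm of any local section of $E^*$ is plurisubharmonic. For the section $fU\mapsto f$ this logarithm is $\F/2$.

\subsection{The local product}
If (1.1) holds, then $\F-h$ is constant. Assume conversely that $\F$ is pluriharmonic. Subtracting it from $\phi$ we may suppose that $\F=0$, and we write $\mu_t=e^{-\phi_t}$. Then $U$ is a section of $E$, and it is flat by (5.1). Let $\gamma_1,\dots,\gamma_m$ be the fields given by Theorem 1.3, over a polydisk centered at $b=0$.

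The quotients $\V_j=\gamma_j/U$ are holomorphic vector fields outside $Z$. By normality they extend to derivations of the structure sheaf of $\X$, and $\V_j(t_k)=\delta_{jk}$. Let $f$ be smooth with compact support in $\X_{reg}$. Using the test section $\xi=(\pi^*\bar f)\,U$ we get
$$
\int\V_j(f)\,d\mu=0.
$$
Since $\mu$ is real, it is invariant under both the real and the imaginary part of $\V_j$.

Holomorphic vector fields on a complex space have local holomorphic flows, \cite{Kaup}. As $p$ is proper,
$$
F(z,t)=\exp(t_1\V_1)\circ\dots\circ\exp(t_m\V_m)(z)
$$
is defined for $z$ in the complex space $X_0$ and $t$ small. It is an isomorphism onto the preimage of a small polydisk, and its inverse is obtained by running the flows backwards. In particular $X_0$ is reduced and normal. Each flow preserves $\mu$. A plurisubharmonic function is determined everywhere by its values almost everywhere, so the flows preserve the metric $\phi$ at every point of $\X_{reg}$. They also preserve $dt_1\wedge\dots\wedge dt_m$. Hence $F_t^*\mu_t=\mu_0$ for all small $t$, which is (1.1). The statement about $\ddbar\phi$ follows.

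\subsection{Locally constant transition functions}
Every holomorphic vector field $Y$ over an open subset of $B$ projects to a field $p_*Y$ on the base. Let $\A$ be the sheaf of those $Y$ for which
\be
\int_{X_t}Y(f)\,d\mu_t=(p_*Y)\int_{X_t}f\,d\mu_t
\ee
for all smooth functions $f$. It is closed under Lie brackets. In a trivialization as above, its sections are the fields $\sum b_k(t)\partial/\partial t_k+V_t$, where the $b_k$ are holomorphic and $V_t$ is a holomorphic function of $t$ with values in the finite dimensional space
$$
\mathfrak t=\Big\{V\in H^0(X_0,T_{X_0});\ \int V(f)\,d\mu_0=0\text{ for all smooth }f\Big\}.
$$
So $\A$ is a vector bundle that maps onto $T_B$. Call the kernel $\T$.

Assume that $\X$ has a K\"ahler form $\omega$, and give $\A$ the metric
$$
(Y,S)=\int_{X_t}\langle Y,S\rangle_\omega\,d\mu_t .
$$
The integrand is locally $Y\bar S\rho$, with $\rho$ a potential of $\omega$. It is therefore smooth, and
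$$
Y\langle Y',S\rangle_\omega-Y'\langle Y,S\rangle_\omega=\langle[Y,Y'],S\rangle_\omega
$$
for holomorphic fields. By (5.2)
\be
(p_*Y)(Y',S)-(p_*Y')(Y,S)=([Y,Y'],S).
\ee
Take first $Y=\partial/\partial t_k$ and $Y'$ a constant element of $\mathfrak t$. We find that $(S,Y')$ is holomorphic for every section $S$ of $\A$, so $\T^\perp$ is a holomorphic subbundle. Take next $Y,Y'$ in $\T^\perp$ and $S$ in $\T$. Then (5.3) shows that $\T^\perp$ is closed under brackets. The lifts of the coordinate fields to $\T^\perp$ thus commute and define a flat holomorphic connection. Using these lifts in section 5.2 we obtain (i).

\subsection{Time independence}
In the situation of (ii), let $A_t$ be the set of $V$ in $H^0(X,T_X)$ such that, at the point $t$,
$$
\frac{\partial}{\partial t}\int_Xf\,d\mu_t=\int_XV(f)\,d\mu_t\quad\text{for all smooth $f$ on $X$}.
$$
This is a nonempty complex affine space, and it depends only on $\Re t$. By the description of $\A$, over a small disk any $V\in A_{t_0}$ is the value at $t_0$ of a holomorphic family $V_\tau\in A_\tau$. Fix $t$ in the disk. Then $V_\tau\in A_t$ for $\tau$ on the vertical segment through $t$, and hence for all $\tau$ by the identity theorem. In particular $V\in A_t$. So $A_t$ is locally constant, and therefore constant. For $V$ in this space, $\partial/\partial t+V$ preserves $\mu$, and the flow of $V$ satisfies $F_t^*\mu_t=\mu_0$. This completes the proof of Theorem 1.2. \qed

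\section{The Bando-Mabuchi theorem on singular spaces}

Let $X$ be a connected compact normal space of dimension $n$, with a K\"ahler modification $\pi:\tilde X\to X$. Let $\theta$ be a smooth closed real $(1,1)$-form on $X$ with local potentials, such that the class of $\pi^*\theta$ is big. Let $\chi$ be a metric on $-K_X$ over $X_{reg}$ with $i\ddbar\chi=\theta+\eta$, where $\eta$ is a positive current. The twisted K\"ahler-Einstein equation ${\rm Ric}(T)=T+\eta$, for $T=\theta+i\ddbar u$, is
\be
\langle(\theta+i\ddbar u)^n\rangle=e^{-u-\chi}.
\ee
We consider $\theta$-plurisubharmonic solutions with minimal singularities on $\tilde X$. The next theorem is in \cite{BBEGZ} for log Fano pairs and in \cite{LSWZ} for smooth $X$. Its deduction from Theorem 1.2 is the argument of \cite[sections 5--7]{B15}.

\begin{thm}
If $T_0$ and $T_1$ are two solutions, there is a holomorphic vector field $V$ on $X$, with $V\rfloor\eta=0$, whose time one flow satisfies $F^*T_1=T_0$.
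\end{thm}

\begin{proof}
Join the potentials by the weak geodesic $u_t$ on $\tilde X$. It satisfies $|u_t-u_s|\leq C|t-s|$, and the normalized Monge-Amp\`ere energy $\E$ is affine along it, \cite[section 3]{DDL}. The metric $\phi_t=\chi+u_t$ is plurisubharmonic on $X_{reg}$ times the strip. So $\F$ is convex, and it is continuous on $[0,1]$. Let $\mu_t$ be $e^{-\phi_t}$ normalized to have mass one.

By (6.1) and the concavity of $\E$, \cite{BEGZ}, we have $\E(u_t)-\E(u_j)\leq\int(u_t-u_j)\,d\mu_j$ for $j=0,1$. Differentiating at the end points gives
$$
\F'(1-)\leq\frac{d}{dt}\E(u_t)\leq\F'(0+).
$$
Hence $\F$ is affine. Theorem 1.2 gives a field $V$ with $F_t^*\mu_t=\mu_{t_0}$ after moving the origin to an interior point $t_0$. By continuity this extends to the end points, so the time one flow satisfies $F^*(T_1+\eta)=T_0+\eta$.

The field $\partial/\partial t+V$ annihilates $i\ddbar_{t,X}\phi$, which is the sum of the positive currents $\eta$ and $\theta+i\ddbar_{t,X}u$. By the Cauchy inequality it annihilates each of them. Thus $V\rfloor\eta=0$ and $F^*\eta=\eta$, and the theorem follows.
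\end{proof}

\section{A quantitative version}

We now prove Theorem 1.4. Constants depend only on $X$, $\omega$ and $c$. Write $x=\Re t$, and let $\|\cdot\|_x$ be the norm in $L^2(X,e^{-\phi_x})$.

\subsection{An almost holomorphic lift}
We apply section 3 to $M=X\times(\{|x|<1\}/i{\mathbb Z})$, with a product K\"ahler form and $L=-K_M$, so that $G$ is trivial. Take
$$
\psi=-4\log(1-x^2),\qquad w=\psi'/2-\lambda,\qquad\beta=\partial/\partial t.
$$
The constant $\lambda$ is chosen so that $w$ is orthogonal to constants. Then $w$ is orthogonal to all holomorphic functions, since their mean values over the circles do not depend on $x$. We have $\int\psi'e^{-\psi}=0$, $\int\psi'^2e^{-\psi}=\int\psi''e^{-\psi}$ and $e^{-\F}=1+O(\varepsilon)$. Hence $\lambda$ and $Q(\beta)-\|w\|^2$ are $O(\varepsilon)$.

Fix a small $\delta$ in Corollary 3.2. After averaging we may assume that $s$, $\gamma$ and $r$ are independent of $\Im t$. Write $\gamma=(1+b)\partial/\partial t+v$, with $v$ tangent to $X$. Then $v^\flat=\dbar_Xs$, and with $J=(-3/4,3/4)$
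\be
\int_J\big(\|\dbar_Xv\|_x^2+\|\partial_xv\|_x^2+\|b\|_x^2+\|\partial_xb\|_x^2+\|r\|_x^2\big)\,dx\leq C\varepsilon .
\ee
Formula (3.3) says that
\be
\int\gamma(f)\,e^{-\phi}=\int fr\,e^{-\phi}
\ee
for smooth functions $f$ with compact support in $M$.

\subsection{The vector field}
Let $\mathfrak h$ be the space of holomorphic fields $H$ on $X$ for which $H^\flat$ is $\dbar$-exact, and let $\Pi$ be the orthogonal projection onto $\mathfrak h$ in $L^2(\omega^n)$. The operator $\dbar$ has closed range on sections of $W_\omega$ over $X$. By (2.2) and the lower bound for $e^{-\phi_x}$, we get for almost every $x$
$$
\|v-\Pi v\|_{L^2(\omega^n)}\leq C\|\dbar_Xv\|_x .
$$
As in \cite[Lemma 6.3]{B15}, this improves to $\|v-\Pi v\|_x\leq C\|\dbar_Xv\|_x$. Indeed, on each of finitely many coordinate balls H\"ormander's theorem solves $\dbar v'=\dbar_Xv$ with $\|v'\|_x\leq C\|\dbar_Xv\|_x$. The difference $v-\Pi v-v'$ is holomorphic, so on a smaller ball it is bounded pointwise by its unweighted norm, and $e^{-\phi_x}$ has bounded mass.

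The curve $\Pi v(x)$ in $\mathfrak h$ has derivative at most $C\|\partial_xv\|_x$. So it stays within $C\sqrt\varepsilon$ of $V:=\Pi v(0)$ on $J$. Therefore
\be
R:=\gamma-\partial/\partial t-V\quad\text{satisfies}\quad\int_J\|R\|_x^2\,dx\leq C\varepsilon.
\ee

To bound $V$, write $V^\flat=\dbar\sigma$ with $\|\sigma\|_{C^1}\leq C\sup|V|$. Take $f=\chi(x)\bar\sigma$ in (7.2), where $\chi\geq0$ is a fixed cutoff function on $J$. Since $V(\bar\sigma)=|V|^2$ and $\mathfrak h$ has finite dimension, (7.1) and (7.3) give $\sup|V|^2\leq C\sup|V|$. So $\sup|V|\leq C$.

\subsection{Transport of the volume forms}
Let $g$ be real with $\|g\|_{C^1}\leq1$, and put $g_x=g\circ F_{-x}$. Then $g_x$ is bounded in $C^1$, and it is annihilated by the real part of $\partial/\partial t+V$. Taking $f=\chi(x)g_x$ in (7.2), with $\chi$ arbitrary, we see that
$$
I(x)=\int_X(1+\Re b)\,g_x\,e^{-\phi_x}
$$
has the distributional derivative
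$$
I'(x)=2\Re\int_X\big(R(g_x)-rg_x\big)e^{-\phi_x}.
$$
By (7.1) and (7.3), the essential oscillation of $I$ on $J$ is at most $C\sqrt\varepsilon$.

The volume forms $e^{-\phi_x}$ are continuous in $L^1$, since their densities are log-concave in $x$ and $\F$ is continuous. It is therefore enough to prove that
\be
\int_X|b|\,e^{-\phi_x}\leq C\sqrt\varepsilon\quad\text{for almost every $x$ with }|x|<5/8 .
\ee
Write $e^{-\phi_x}=c\,e^{u_x}\omega^n$. At almost every point of $X$, $u_x$ is nonnegative and concave in $x$. Thus $u_{x'}\geq(1-|x'-x|)u_x\geq u_x-1$ on an interval in $J$ that starts at $x$ and has length $1/(8+8u_x)$. Estimating $b(x)$ by $b$ and its derivative on this interval gives
$$
|b(x)|^2e^{u_x}\leq C(1+u_x)\int_J\big(|b|^2+|\partial_xb|^2\big)e^{u_{x'}}dx'.
$$
By (7.1) and the Cauchy inequality, (7.4) follows once $\int(1+u_x)e^{u_x}\omega^n$ is bounded.

The functions $-u_x$ belong to the set of nonpositive ${\rm Ric}(\omega)$-plurisubharmonic functions $-u$ with $\int e^u\omega^n\leq e/c$. This set is compact in $L^1$. For each of its members, $e^{au}$ is integrable for some $a>1$, by the openness theorem \cite{Bopen}. By \cite[Theorem 0.2]{DK}, after decreasing $a$ slightly the integral of $e^{au}$ stays bounded on a neighbourhood of that member. A finite covering gives the required bound. \qed

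\section{Examples}

The first two examples show that (K) is needed in Theorem 1.2.

\begin{ex}
Let $X\to\Po^1$ be the twistor space of a K3 surface, \cite{HKLR}. Then $H^{0,1}(X)=0$, and $-K_X$ is the pullback of $\mathcal O(4)$. Over $\zeta\in\C$ the fibre has a holomorphic $2$-form, quadratic in $\zeta$, whose squared $L^2$-norm is a constant times $(1+|\zeta|^2)^2$. With $x=\Re t$, put
$$
\phi_t=4\log(e^{-x}+e^x|\zeta|^2)+\log(1+2\cosh2x).
$$
This metric is smooth, plurisubharmonic and independent of $\Im t$. Since
$$
\int_0^\infty\frac{(1+r)^2\,dr}{(e^{-x}+e^xr)^4}=\frac{1+2\cosh2x}3,
$$
the function $\F$ is constant. But the second term of $\phi_t$ is strictly convex, so no lift of $\partial/\partial t$ annihilates $i\ddbar\phi$, and (1.1) fails.
\end{ex}

\begin{ex}
Let $X_t$ be the quotient of $\C^2$ by the lattice $\{(a+t\bar b,b);\ a,b\in{\mathbb Z}[i]\}$, and let $e^{-\phi_t}$ be Lebesgue measure. All fibres are K\"ahler and have the same volume. The Kodaira-Spencer class is a nonzero multiple of $d\bar z_2\otimes\partial/\partial z_1$, so the family is not locally trivial.
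\end{ex}

\begin{ex}
For a general line bundle, the forms in Theorem 1.3 need not come from holomorphic vector fields. Let $f=P_1/P_0$ be a rational function of degree $d$ on $\Po^1$, in lowest terms, and let $L=\mathcal O(2d)$. Put
$$
\phi_t=2\log(|P_0|^2+|e^tP_1|^2),\qquad\hat u=P_0^2\,d(e^tf).
$$
Then $\partial^\phi\hat u=0$, so $U=dt\wedge\hat u$ is flat. The only lift of $\partial/\partial t$ that annihilates $i\ddbar\phi$ is $\partial/\partial t-(f/f')\partial/\partial\zeta$. It has poles if $f$ has a critical value other than $0$ and $\infty$.
\end{ex}

\begin{ex}
The exponent in Theorem 1.4 is optimal. On $\Po^1$, let $e^{-\phi_0}$ be the round probability measure and $f$ a nonzero real spherical harmonic of degree two. For $A$ large and $\kappa$ small,
$$
\phi_t=\phi_0+\kappa xf+A\kappa^2x^2
$$
is plurisubharmonic for $|x|<2$, and $\F=O(\kappa^2)$. We have $e^{-\phi_{1/2}}=(1-\kappa f/2+O(\kappa^2))e^{-\phi_0}$. The orbit of $e^{-\phi_0}$ under the M\"obius group is a manifold whose tangent space at $e^{-\phi_0}$ consists of the harmonics of degree one. Testing against harmonics of degrees one and two, we see that the distance from $e^{-\phi_{1/2}}$ to this orbit, in the norm dual to $C^1$, is at least a constant times $\kappa$.
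\end{ex}

\begin{thebibliography}{99}

\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi: {\it K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).

\bibitem{B09} B. Berndtsson: {\it Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. 169 (2009).

\bibitem{B09b} B. Berndtsson: {\it Positivity of direct image bundles and convexity on the space of K\"ahler metrics}, J. Differential Geom. 81 (2009).

\bibitem{B11} B. Berndtsson: {\it Strict and non strict positivity of direct image bundles}, Math. Z. 269 (2011).

\bibitem{B15} B. Berndtsson: {\it A Brunn-Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry}, Invent. Math. 200 (2015); arXiv:1303.4975.

\bibitem{Bopen} B. Berndtsson: {\it The openness conjecture for plurisubharmonic functions}, arXiv:1305.5781.

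\bibitem{BP} B. Berndtsson, M. P\u aun: {\it Bergman kernels and the pseudoeffectivity of relative canonical bundles}, Duke Math. J. 145 (2008).

\bibitem{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi: {\it Monge-Amp\`ere equations in big cohomology classes}, Acta Math. 205 (2010).

\bibitem{Cao} J. Cao: {\it Ohsawa-Takegoshi extension theorem for compact K\"ahler manifolds and applications}, in Complex and symplectic geometry, Springer INdAM Ser. 21 (2017).

\bibitem{CGP1} J. Cao, H. Guenancia, M. P\u aun: {\it Variation of singular K\"ahler-Einstein metrics: Kodaira dimension zero}, arXiv:1908.08087.

\bibitem{CGP2} J. Cao, H. Guenancia, M. P\u aun: {\it Curvature formula for direct images of twisted relative canonical bundles endowed with a singular metric}, arXiv:2102.02744.

\bibitem{CH} J. Cao, A. H\"oring: {\it A decomposition theorem for projective manifolds with nef anticanonical bundle}, J. Algebraic Geom. 28 (2019).

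\bibitem{DDL} T. Darvas, E. Di Nezza, C. H. Lu: {\it On the singularity type of full mass currents in big cohomology classes}, Compos. Math. 154 (2018).

\bibitem{D82} J.-P. Demailly: {\it Estimations $L^2$ pour l'op\'erateur $\dbar$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem{DK} J.-P. Demailly, J. Koll\'ar: {\it Semi-continuity of complex singularity exponents and K\"ahler-Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).

\bibitem{DPS} J.-P. Demailly, T. Peternell, M. Schneider: {\it Pseudo-effective line bundles on compact K\"ahler manifolds}, Internat. J. Math. 12 (2001).

\bibitem{DNWZ} F. Deng, J. Ning, Z. Wang, X. Zhou: {\it Positivity of holomorphic vector bundles in terms of $L^p$-estimates for $\dbar$}, Math. Ann. 385 (2023).

\bibitem{GR} H. Grauert, R. Remmert: {\it Plurisubharmonische Funktionen in komplexen R\"aumen}, Math. Z. 65 (1956).

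\bibitem{HKLR} N. Hitchin, A. Karlhede, U. Lindstr\"om, M. Ro\v cek: {\it Hyperk\"ahler metrics and supersymmetry}, Comm. Math. Phys. 108 (1987).

\bibitem{Kaup} W. Kaup: {\it Infinitesimale Transformationsgruppen komplexer R\"aume}, Math. Ann. 160 (1965).

\bibitem{LSWZ} Y. Li, H. Sun, Z. Wang, X. Zhou: {\it A solution to Berndtsson's problem and uniqueness of twisted KE currents}, arXiv:2609.18141.

\bibitem{Mat} S. Matsumura: {\it Injectivity theorems with multiplier ideal sheaves for higher direct images under K\"ahler morphisms}, arXiv:1607.05554.

\bibitem{MWWZ} S. Matsumura, J. Wang, X. Wu, Q. Zhang: {\it Beauville-Bogomolov-Yau decomposition for K\"ahler generalized pairs}, arXiv:2506.23218.

\bibitem{Prill} D. Prill: {\it The divisor class groups of some rings of holomorphic functions}, Math. Z. 121 (1971).

\bibitem{Wang} J. Wang: {\it On the Iitaka conjecture $C_{n,m}$ for K\"ahler fibre spaces}, arXiv:1907.06705.

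\bibitem{Wu} X. Wu: {\it On the hard Lefschetz theorem for pseudoeffective line bundles}, Internat. J. Math. 32 (2021).

\end{thebibliography}

\end{document}
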